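\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ws}{W^{\mathrm{s}}}
\newcommand{\Wu}{W^{\mathrm{u}}}
\newcommand{\Wss}{W^{\mathrm{ss}}}
\newcommand{\Wuu}{W^{\mathrm{uu}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ta}{\mathtt{a}}
\newcommand{\tb}{\mathtt{b}}
\newcommand{\tA}{\mathtt{A}}
\newcommand{\tB}{\mathtt{B}}
\newcommand{\tW}{\mathtt{W}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}
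\DeclareMathOperator{\diag}{diag}

\title[Robust cycles of co-index two via one strong connection]{Robust heterodimensional cycles of co-index two\\ via a single strong connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study heterodimensional cycles between saddles $P$ and $Q$ of unstable indices $\ell$ and $\ell+2$, in the partially hyperbolic setting of Barrientos, D\'iaz, Ki, Lizana, and P\'erez. For every $1\le r\le\infty$ we determine exactly which contours generate robust cycles of co-index two under $C^r$ perturbations.

For $r=1$, it is necessary and sufficient that one heteroclinic orbit lie in the strong unstable manifold of $Q$ or in the strong stable manifold of $P$. For $r\ge2$, this orbit must also avoid an explicit obstruction, given by signs and one modulus. In both cases we obtain basic sets of indices $\ell$, $\ell+1$, and $\ell+2$, any two of which form a $C^1$ robust cycle.

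We also construct a diffeomorphism of the four-sphere with a cycle of co-index two which is not a $C^1$ limit of diffeomorphisms with robust cycles of co-index two. Thus the Bonatti--D\'iaz theorem on co-index one does not extend to co-index two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Framework}\label{ss.frame}
Two transitive hyperbolic sets whose unstable bundles have dimensions $i<j$ (their \emph{u-indices}) form a \emph{heterodimensional cycle of type $(i,j)$} if the unstable set of each one meets the stable set of the other. The number $j-i$ is the \emph{co-index}. The cycle is \emph{$C^r$ robust} if the continuations of the two sets form a cycle for every $C^r$ nearby diffeomorphism. It is robust \emph{in} an open set $U$ if the continuations, and a connecting orbit in each direction, can always be found in $U$.

Every cycle of co-index one between saddles is approximated by robust ones. This is due to Bonatti and D\'iaz \cite{BD08} in the $C^1$ topology and to Li and Turaev \cite{LT} in higher regularity. For co-index two, Barrientos, D\'iaz, Ki, Lizana, and P\'erez \cite[Theorem A]{BDKLP} proved that a \emph{non-escaping} cycle of type $(\ell,\ell+2)$ is $C^1$ approximated by robust cycles of types $(\ell,\ell+2)$, $(\ell,\ell+1)$, and $(\ell+1,\ell+2)$. Their hypothesis asks for four suitably placed heteroclinic orbits, two in the strong unstable manifold of one saddle and two in the strong stable manifold of the other. They leave open the case of smoother perturbations, and ask whether the resulting hyperbolic sets can lie in one transitive set. One would also like to know whether any hypothesis is needed at all. We address these three points.

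Throughout, $M$ is a closed manifold of dimension $d\ge4$ and $f$ is a diffeomorphism of $M$ with saddles $P$ and $Q$ of u-indices $\ell$ and $\ell+2$. As in \cite{BDKLP}, we take them to be fixed; for periodic saddles one uses the return maps near $P$ and $Q$ in place of $f$. We assume that at both saddles there is an invariant splitting
\begin{equation}\label{e.split}
E_0\oplus E_1\oplus E_2\oplus E_3,\qquad \dim E_1=\dim E_2=1,\quad \dim E_3=\ell,
\end{equation}
with the moduli of the eigenvalues increasing strictly from each space to the next. The \emph{central multipliers} are the eigenvalues $\alpha_i$ at $P$ and $\beta_i$ at $Q$ along $E_i$, $i=1,2$. Thus $|\alpha_1|<|\alpha_2|<1<|\beta_1|<|\beta_2|$. The strong manifolds $\Wss(P)$ and $\Wuu(Q)$ are those tangent to $E_0\oplus E_1$ and to $E_2\oplus E_3$, see \cite{HPS}.

\begin{defi}[Contours and strong connections]\label{d.contour}
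A \emph{contour} is a set
\begin{equation}\label{e.contour}
\Upsilon=\{P,Q\}\cup\cO(Y)\cup\cO(K),
\end{equation}
where $\cO$ denotes the orbit, $Y\in\Wu(P)\cap\Ws(Q)$, and $K\subset\Wu(Q)\cap\Ws(P)$ is a nonempty finite set of points with distinct orbits. It is \emph{dominated} if \eqref{e.split} extends to a dominated splitting over $\Upsilon$. A point of $K$ is a \emph{strong connection} if it belongs to $\Wuu(Q)$ or to $\Wss(P)$.
\end{defi}

A non-escaping contour is a dominated contour with four strong connections, subject to conditions on their relative positions. If $f$ is $C^2$, we call a strong connection \emph{blocked} when certain signs are positive and a certain modulus is larger than one, see Definition~\ref{d.blocked}.

\begin{mainthm}\label{t.A}
Let $1\le r\le\infty$ and let $f$ be a $C^r$ diffeomorphism with a dominated contour $\Upsilon$. The following are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=0.9cm]
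\item $\Upsilon$ contains a strong connection which, if $r\ge2$, is not blocked.
\item For every neighbourhood $U$ of $\Upsilon$, $f$ is a $C^r$ limit of diffeomorphisms with a $C^r$ robust cycle of type $(\ell,\ell+2)$ in $U$.
\item For every neighbourhood $U$ of $\Upsilon$, $f$ is a $C^r$ limit of diffeomorphisms with three basic sets, of u-indices $\ell$, $\ell+1$, and $\ell+2$, any two of which form a $C^1$ robust cycle in $U$.
\end{enumerate}
\end{mainthm}

In the $C^1$ topology the construction needs no domination along the heteroclinic orbits.

\begin{mainthm}\label{t.B}
Let $f$ be a $C^1$ diffeomorphism with a contour, dominated or not, containing a strong connection. Then \textup{(3)} holds with $r=1$. Moreover, the approximating diffeomorphisms can be chosen so that the three basic sets lie in one homoclinic class.
\end{mainthm}

Theorem~\ref{t.B} contains \cite[Theorem A]{BDKLP}, with one strong connection in place of four, and it answers the first part of \cite[Question 1]{BDKLP}.

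The obstructions in Theorem~\ref{t.A} concern the dynamics near the contour. They leave open the possibility that every cycle of co-index two generates robust cycles of co-index two somewhere in the manifold. This is not the case.

\begin{mainthm}\label{t.C}
There is a $C^\infty$ diffeomorphism $f$ of $\mathbb S^4$, with a cycle of type $(1,3)$ between two fixed saddles, such that no diffeomorphism in some $C^1$ neighbourhood of $f$ has a robust cycle of co-index two.
\end{mainthm}

\begin{remark}
A non-escaping contour has an unblocked connection whenever some central multiplier is negative, or alternative (b) occurs in either item of condition (NE2) of \cite{BDKLP}. In these cases their theorem holds in every regularity. However, (NE2) does not prevent all four connections from being blocked. Then robust cycles of co-index two appear near the contour under $C^1$ perturbations, but not under $C^2$ perturbations.
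\end{remark}

\begin{remark}
We do not treat non-real central multipliers, or contours with several orbits in $\Wu(P)\cap\Ws(Q)$. We also do not claim that the class in Theorem~\ref{t.B} contains the continuations of $P$ and $Q$.
\end{remark}

\subsection{Blenders and earlier constructions}
The robustness of our cycles comes from blenders \cite{BD96}, which we detect through a covering property of an iterated function system, as in \cite{NP,BKR}. Robust cycles of large co-index were obtained from products with horseshoes in \cite{BKR}, and robust cycles of co-index two from certain homoclinic tangencies in \cite{BDP}.

Asaoka \cite{Asa} showed how two blenders can share a deficit of dimensions, and \cite{BDKLP} brought this idea to cycles. Our Lemma~\ref{l.connect} is a version of Asaoka's induction, written with Shilnikov's cross maps \cite{SSTC}. The sign and the modulus in Definition~\ref{d.blocked} are the analogues of those used by Li and Turaev \cite{LT} in co-index one, and case (I) of Proposition~\ref{p.capture} is their mechanism for producing a blender.

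In \cite{BDKLP} each of the two blenders is born from its own strong connections. Here both are born near the same heteroclinic point. The second one appears only after the cycle is unfolded, and it comes from the nonlinearity of a transition map.

Theorem~\ref{t.C} should be compared with the fragile cycles of \cite{BD12}. Those cycles have co-index one and do generate robust cycles, though not ones involving the initial saddles. In Theorem~\ref{t.C} all hyperbolic sets are allowed.

\section{Setting and sketch of the proof}

\subsection{Blocked connections}
Let $f$ be $C^2$ and let $\Upsilon$ be dominated. Take charts centred at $P$ and $Q$, and linear forms $\omega_P$ and $\omega_Q$ with kernel $E_0\oplus E_1\oplus E_3$. Define
\begin{equation}\label{e.xieta}
\eta=\lim_{j\to\infty}\alpha_2^{-j}\,\omega_P\circ f^j\ \text{ on }\Ws(P),
\qquad
\xi=\lim_{j\to\infty}\beta_2^{j}\,\omega_Q\circ f^{-j}\ \text{ on }\Wuu(Q).
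\end{equation}
The function $\omega_P\circ f-\alpha_2\omega_P$ vanishes to second order at $P$, and $\alpha_2$ is the leading eigenvalue of the contraction $f|_{\Ws(P)}$. Hence the first limit converges geometrically in $C^1$ on compact sets, and so does the second. Thus $\eta$ and $\xi$ are $C^1$, vary continuously with $f$ in the $C^2$ topology, and satisfy $\eta\circ f=\alpha_2\eta$ and $\xi\circ f=\beta_2\xi$. Their differentials do not vanish on the bundle $E_2$.

When $\alpha_2,\beta_2>0$, we choose $\omega_P$ and $\omega_Q$ \emph{compatible}: for some $e\in E_2(Y)$, both $\omega_P(Df^{-j}e)$ and $\omega_Q(Df^je)$ are positive for all large $j$. The sign of $\xi\eta$ is then well defined.

\begin{defi}[Blocked connection]\label{d.blocked}
A point $X\in K\cap\Wuu(Q)$ is \emph{blocked} if
\[
\alpha_2>0,\quad \beta_2>0,\quad \xi(X)\eta(X)>0,\quad\text{and}\quad|\kappa(X)|>1,
\]
where
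\[
\kappa(X)=\frac{d\eta(e)/\eta(X)}{d\xi(e)/\xi(X)},\qquad e\in E_2(X)\setminus\{0\}.
\]
A point of $K\cap\Wss(P)$ is \emph{blocked} if it is blocked for $f^{-1}$.
\end{defi}

\subsection{Organization and ingredients}
Put
\[
\theta_i=-\frac{\log|\beta_i|}{\log|\alpha_i|},\qquad 0<\theta_1<\theta_2 .
\]
Consider an orbit that spends $m$ iterates near $P$ and then $n$ iterates near $Q$. The direction $E_i$ is neutral along it when $m/n$ is close to $\theta_i$. So a hyperbolic set of u-index $\ell$ needs returns with $m/n\gtrsim\theta_2$, and one of u-index $\ell+2$ needs returns with $m/n\lesssim\theta_1$. The issue is whether one unfolding allows both.

In Section~\ref{s.limit} we see that near a strong connection it does, and that the two kinds of returns converge to two families of interval maps. In Section~\ref{s.cover} we choose the parameters so that both families have a covering property. In Section~\ref{s.connect} we connect the resulting blenders, which proves (1)$\Rightarrow$(3) and Theorem~\ref{t.B}. The implication (3)$\Rightarrow$(2) is trivial.

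In Section~\ref{s.obstruction} we prove (2)$\Rightarrow$(1) by following the difference of two orbits that pass near $Y$. The same estimate gives Theorem~\ref{t.C} in Section~\ref{s.example}.

\section{Simple contours and limit dynamics}\label{s.limit}

In Sections~\ref{s.limit}--\ref{s.connect} we may replace $f$ by $f^{-1}$ and discard points of $K$. So we assume that $K=\{X\}$ with $X\in\Wuu(Q)$.

\subsection{Simple contours}
We call the contour \emph{simple} if $f$ is $C^\infty$ and (S1)--(S5) below hold.

\smallskip
\noindent(S1) In smooth coordinates $y=(y_0,y_1,y_2,y_3)$ near $P$ and $x=(x_0,x_1,x_2,x_3)$ near $Q$, the map $f$ equals
\[
A=\diag(A_0,\alpha_1,\alpha_2,A_3)\qquad\text{and}\qquad B=\diag(B_0,\beta_1,\beta_2,B_3).
\]
The numbers $1$, $1/\theta_1$, $1/\theta_2$ are rationally independent.

\smallskip
We use these coordinates on products of balls $U_P$ and $U_Q$, for adapted norms. We take them so small that the orbits of $X$ and $Y$ both leave $\overline{U_P\cup U_Q}$. Perturbations near such outer points do not affect (S1). Passing to iterates, let $X\in\Wu_\loc(Q)$ and $Y\in\Wu_\loc(P)$. Let $T$ and $S$ be iterates of $f$ with $T(X)\in\Ws_\loc(P)$ and $S(Y)\in\Ws_\loc(Q)$. Near $X$ we write $y$ for $y\circ T$.

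\smallskip
\noindent(S2) Near $Y$, the relation $x=S(y)$ can be written as
\[
(x_0,x_1,y_2,y_3)=\Sigma(y_0,y_1,x_2,x_3),\qquad \Sigma=(\Sigma_0,\Sigma_1,\Sigma_2,\Sigma_3),
\]
and $c_1=\partial_{y_1}\Sigma_1(0)$ and $c_2=\partial_{x_2}\Sigma_2(0)$ are nonzero. Note that $\Sigma_1(0)=\Sigma_2(0)=0$.

\smallskip
\noindent(S3) The functions $(s,u,v,w)=(x_0,x_1,y_2,y_3)$ are coordinates near $X$. In them $X=(0,0,v_0,0)$, where $u=0$ because $X\in\Wuu(Q)$. The numbers $v_0$ and $x_2(X)$ are nonzero, and so are $\partial_vx_2$, $\partial_v^2x_2$, $\partial_uy_1$, $\partial_u^2y_1$ at $X$.

\smallskip
Put $h_\ta(v)=x_2(0,0,v,0)$. For $\omega_P=dy_2$ and $\omega_Q=dx_2$ we have $\eta=y_2$ and $\xi=x_2$. If $\alpha_2,\beta_2>0$, these forms are compatible exactly when $c_2>0$. The modulus is $\kappa=h_\ta(v_0)/(v_0h_\ta'(v_0))$.

\smallskip
\noindent(S4) One of the following holds:
\begin{enumerate}[leftmargin=1.3cm]
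\item[(I)] $\alpha_2>0$, $\beta_2>0$, $c_2v_0h_\ta(v_0)>0$, and $|\kappa|<1$;
\item[(II)] at least one of $\alpha_2$, $\beta_2$, $c_2v_0h_\ta(v_0)$ is negative.
\end{enumerate}

\noindent(S5) $\kappa\ne1$, and for all $j\ge1$ the numbers $\log|\alpha_2^{-j}\varrho_j|$ and $\log|\beta_2^{-j}\varrho_j|$ are rationally independent, where
\[
\varrho_j=-\frac{1-\alpha_2^j}{(1-\beta_2^{-j})\,\kappa}.
\]
Given $\alpha_2$ and $\beta_2$, this excludes countably many values of $\kappa$.

\begin{lem}\label{l.simple}
Suppose that $r=1$, or that $r\ge2$, the contour is dominated, and $X$ is not blocked. Then there are arbitrarily $C^r$ small perturbations of $f$ having a simple contour arbitrarily close to $\Upsilon$.
\end{lem}

\begin{proof}
We use two local perturbations, supported near one point of a heteroclinic orbit. A \emph{translation} joins a nearby point of the incoming invariant manifold to a nearby point of the outgoing one. A \emph{homothety} fixes the point and has scalar derivative there. Along the orbit of $X$, a homothety preserves the bundles and multiplies $\kappa$ by its ratio.

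If $r\ge2$ and $\alpha_2,\beta_2>0$, a small translation or homothety gives $\xi(X)\eta(X)<0$, or $\xi(X)\eta(X)>0$ and $|\kappa|<1$. These inequalities survive all further $C^2$ small perturbations that keep the connections.

Approximate $f$ by a $C^\infty$ diffeomorphism for which $1,1/\theta_1,1/\theta_2$ are rationally independent and the eigenvalues at $P$ and at $Q$ are non-resonant. Compact parts of the invariant manifolds, including $\Wuu(Q)$, move little. So two small translations restore the connections. A $C^\infty$ diffeomorphism is $C^\infty$ linearizable at a non-resonant hyperbolic fixed point \cite{Ste}, and this gives (S1). Conditions (S2) and (S3) are open and dense conditions on the $1$-jet of $S$ at $Y$ and the $2$-jet of $T$ at $X$. If $r\ge2$, then (S4) now holds.

If $r=1$, insert homotheties of ratio $1-\varepsilon$, with disjoint supports, at $N$ points of the forward orbit of $X$. Their $C^1$ size is $O(\varepsilon)$ independently of $N$, and $\kappa$ is multiplied by $(1-\varepsilon)^N$. Shrink $U_P$ and restore (S3) if necessary. For large $N$ we get (S4).

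In both cases, a last small homothety gives (S5).
\end{proof}

\subsection{The unfolding and its limit maps}
Let the contour be simple. For small $t=(t_1,t_2)$, perturb $f$ near one point of $\cO(Y)$ so that $S$ becomes
\[
S_t(y)=S\big(y-(0,0,t_2,0)\big)+(0,t_1,0,0).
\]
This adds $(0,t_1,t_2,0)$ to $\Sigma$. The resulting diffeomorphisms $f_t$ tend to $f$ in $C^\infty$ as $t\to0$.

Let $V$ be a small neighbourhood of $X$. For large $m$ and $n$, a \emph{passage} $(m,n)$ is an orbit segment from $z\in V$ to $z'=B^nS_tA^mT(z)\in V$. Write $y=y(z)$ and $x'=x(z')$. By (S2), such a passage exists when
\begin{equation}\label{e.passage}
\begin{aligned}
s'&=B_0^n\,\Sigma_0(\zeta), & u'&=\beta_1^n\big(t_1+\Sigma_1(\zeta)\big),\\
w&=A_3^{-m}\,\Sigma_3(\zeta), & v&=\alpha_2^{-m}\big(t_2+\Sigma_2(\zeta)\big),
\end{aligned}
\end{equation}
where $\zeta=(A_0^my_0,\ \alpha_1^my_1,\ \beta_2^{-n}x_2',\ B_3^{-n}x_3')$.

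Call a pair of nonzero numbers $(\lambda,\mu)$ \emph{admissible} if there are integers $m_k,n_k,n_k'\to\infty$ with
\[
c_1\alpha_1^{m_k}\beta_1^{n_k}\to\lambda,\qquad c_2\alpha_2^{-m_k}\beta_2^{-n_k'}\to\mu .
\]
By (S1) and Kronecker's theorem, we can prescribe $|\lambda|$, $|\mu|$, and the parities of the three integers. So $\mu$ can have the sign of $c_2$, and it can have either sign if $\alpha_2$ or $\beta_2$ is negative. The sign of $\lambda$ will not matter.

Given also $\sigma\in\mathbb R$ and $\tau$ close to $v_0$, put
\[
g_k=f_t\quad\text{with}\quad t=(\sigma\beta_1^{-n_k},\ \tau\alpha_2^{m_k}).
\]
For fixed $i,j\in\mathbb Z$, the \emph{letter} $\ta_{ij}$ denotes the passage $(m_k+i,n_k'+j)$ of $g_k$, and the letter $\tb_j$ denotes the passage $(m_k,n_k+j)$. We have
\[
\alpha_1^{m_k}\beta_1^{n_k'}\to0,\qquad \alpha_2^{-m_k}\beta_2^{-n_k}\to0,\qquad n_k-n_k'\to\infty .
\]
Together with the ordering of the eigenvalues, this shows that the right-hand sides in \eqref{e.passage} converge in $C^1(V\times V)$. The limit equations are
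\begin{equation}\label{e.limit}
\begin{aligned}
\ta_{ij}\colon\quad (s',u',v,w)&=\big(0,\ 0,\ \alpha_2^{-i}(\tau+\beta_2^{-j}\mu\,x_2(z')),\ 0\big),\\
\tb_j\colon\quad (s',u',v,w)&=\big(0,\ \beta_1^j(\sigma+\lambda\,y_1(z)),\ \tau,\ 0\big).
\end{aligned}
\end{equation}

Fix small compact intervals $I_0$ and $J_0$ centred at $v_0$ and $0$, with $\{0\}\times J_0\times I_0\times\{0\}\subset V$. For $\tau\in\inte I_0$ put $h_\tb(u)=y_1(0,u,\tau,0)$. By (S3), $h_\tb'(0)\ne0$ and $h_\tb''(0)\ne0$. The \emph{limit maps} of the letters are
\[
\psi_{ij}(v)=\alpha_2^{-i}\big(\tau+\beta_2^{-j}\mu\,h_\ta(v)\big),\qquad
\varphi_j(u)=\beta_1^j\big(\sigma+\lambda\,h_\tb(u)\big).
\]
The first acts backward in time and the second acts forward. A nonempty word in the letters $\ta_{ij}$ (an \emph{$\ta$-word}) has a limit map $\psi$, obtained by composition. We define it only at points whose successive images stay in $\inte I_0$. In the same way a $\tb$-word has a limit map $\varphi$ in $\inte J_0$.

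\subsection{Cross maps}
Write $z^-=(s,u)$ and $z^+=(v,w)$. A map $\Phi$ is a \emph{cross map} of a word if, whenever $(z'^-,z^+)=\Phi(z^-,z'^+)$, an orbit segment goes from $z$ to $z'$ along the passages of the word. For small $\delta>0$ let
\[
D=\{|s|\le\delta\}\times J_0\times I_0\times\{|w|\le\delta\}\subset V,
\]
with the norm $\max\{|s|/\delta,|u|,|v|,|w|/\delta\}$. The diameter of $D$ does not depend on $\delta$.

\begin{lem}\label{l.cross}
Consider finitely many words of the kinds below, and let $\varepsilon>0$. If $\delta$ is small and then $k$ is large, these words have cross maps that are $\varepsilon$-close in $C^1$ to the following maps of $(s,u,v',w')$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=0.9cm]
\item For an $\ta$-word with $\psi$ defined on a compact interval $I_*$: the map $(0,0,\psi(v'),0)$, on $D\cap\{v'\in I_*\}$.
\item For a $\tb$-word with $\varphi$ defined on a compact interval $J_*$: the map $(0,\varphi(u),\tau,0)$, on $D\cap\{u\in J_*\}$.
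\item For an $\ta$-word followed by a $\tb$-word, with $\psi$ defined at $\tau$ and $\varphi$ defined at $0$: the constant $(0,\varphi(0),\psi(\tau),0)$, on $D$.
\end{enumerate}
The same holds for the corresponding iterates of every $g$ in a $C^1$ neighbourhood of $g_k$.
\end{lem}

\begin{proof}
For a word of length $N$, the equations \eqref{e.passage} form a system for points $z_0,\dots,z_N$, with data $(z_0^-,z_N^+)$. The limit system \eqref{e.limit} is triangular. Indeed, all the unknown $s$ and $w$ vanish. Each letter $\ta_{ij}$ sets the next $u$ equal to $0$, and each letter $\tb_j$ sets the previous $v$ equal to $\tau$. The remaining $v$ are then found by backward recursion along the $\ta$-word, and the remaining $u$ by forward recursion along the $\tb$-word. In case (c) both recursions start at the junction, which is the point $(0,0,\tau,0)$.

So the Jacobian of the limit system is unipotent. By the implicit function theorem, for large $k$ there are solutions converging in $C^1$ to the limit solution. The limit cross map differs from the stated one only through its dependence on $w'$ in (a) and on $s$ in (b). In our norm this difference is $O(\delta)$ in $C^1$. The last assertion holds because the graph of a fixed iterate of $g$ depends $C^1$ continuously on $g$.
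\end{proof}

\section{Coverings for the limit maps}\label{s.cover}

\begin{defi}[Expanding covering]\label{d.cover}
Consider a family of $C^1$ real functions on an interval. An \emph{expanding covering} consists of nondegenerate compact intervals $I\subset I'$ in the interior of that interval, finitely many compositions $\gamma_i$ of maps of the family, and compact intervals $I_i\subset\inte I'$, such that
\[
\gamma_i(I_i)=I',\qquad |\gamma_i'|>1\text{ on }I_i,\qquad I\subset\bigcup_i\big(I_i\cap\gamma_i^{-1}(\inte I)\big).
\]
The covering \emph{captures} a point if some composition sends that point into $\inte I$.
\end{defi}

An expanding covering persists, with the same $I$ and $I'$, under $C^1$ small changes of the maps.

\begin{lem}\label{l.family}
Let $G_p(t)$ be a $C^1$ function of $(p,t)$. Suppose that at $(p_0,t_0)$ we have $G=t_0$, $|\partial_tG|>1$, and $\partial_pG\ne0$. Suppose also that, on a fixed neighbourhood of $t_0$, each $G_p$ is a $C^1$ limit of compositions from some collection. Then this collection contains an expanding covering with $t_0\in\inte I$.
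\end{lem}

\begin{proof}
Take a small interval $I'$ centred at $t_0$. For $p$ near $p_0$, an inverse branch of $G_p$ contracts $I'$ into its interior. As $p$ varies, the images of $t_0$ under these branches fill an interval $I\subset I'$ around $t_0$. So each $t\in I$ has $G_p(t)=t_0$ for some such $p$. A composition close to this $G_p$ sends a neighbourhood of $t$ into $\inte I$. By compactness, finitely many of them suffice.
\end{proof}

The next lemma uses limits of compositions of a contraction and an expansion, a classical device in the study of groups of germs.

\begin{lem}\label{l.germs}
Let $h$ be smooth, with $h'(t_*)\ne0$ and $h''(t_*)\ne0$. Consider
\[
\gamma_{i,\nu}(t)=t_*+\rho_i\,\frac{h(t)-h(t_*)}{h'(t_*)}+\nu b_i,\qquad i=1,2,
\]
where
\[
0<|\rho_1|<1<|\rho_2|,\qquad \frac{\log|\rho_1|}{\log|\rho_2|}\notin\mathbb Q,\qquad \frac{b_1}{1-\rho_1}\ne\frac{b_2}{1-\rho_2}.
\]
Let $o_i(\nu)$ be the fixed point of $\gamma_{i,\nu}$ near $t_*$. Then there are arbitrarily small $\nu$ for which the two maps have an expanding covering that captures every point attracted to $o_1(\nu)$ by $\gamma_{1,\nu}$. Its compositions have the form $\gamma_{2,\nu}^j\circ\gamma_{1,\nu}^i$ with $i,j\ge1$.
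\end{lem}

\begin{proof}
Take $t_*=0$, and first let $\nu=0$. Let $\chi_i$ be the smooth linearizing coordinate of $\gamma_i$, so that $\chi_i\circ\gamma_i=\rho_i\chi_i$ and $\chi_i'(0)=1$. Comparing quadratic terms gives
\[
\chi_i(t)=t+q_it^2+O(t^3),\qquad q_i=\frac{h''(0)}{2h'(0)(1-\rho_i)}.
\]
In particular $q_1\ne q_2$.

Each $p\in[1/2,2]$ is a limit of numbers $\rho_1^i\rho_2^j$, with even $i,j\to\infty$. On a small neighbourhood of $0$, the corresponding maps
\[
\gamma_2^j\circ\gamma_1^i=\chi_2^{-1}\circ\big(\rho_2^j\,\chi_2\circ\chi_1^{-1}\circ(\rho_1^i\chi_1)\big)
\]
converge in $C^1$ to $G_p=\chi_2^{-1}\circ(p\,\chi_1)$, and all intermediate images stay near $0$. A small $t_0\ne0$ is fixed by $G_{p_0}$ for $p_0=\chi_2(t_0)/\chi_1(t_0)$. At that point $\partial_pG\ne0$ and
\[
\partial_tG=\frac{\chi_2(t_0)\chi_1'(t_0)}{\chi_1(t_0)\chi_2'(t_0)}=1+(q_1-q_2)t_0+O(t_0^2).
\]
Choose $t_0$ with $(q_1-q_2)t_0>0$. Lemma~\ref{l.family} gives an expanding covering with $t_0\in\inte I$. It persists for $|\nu|\le\nu_0$, where $\nu_0>0$ is as small as we please.

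We have $o_i'(0)=b_i/(1-\rho_i)$, so $o_1-o_2$ takes opposite signs at $\pm\nu_0$. Also $\gamma_{2,\nu}^{-N}(t_0)\to o_2(\nu)$ as $N\to\infty$. For large $N$, the intermediate value theorem gives $|\nu|<\nu_0$ with $o_1(\nu)=\gamma_{2,\nu}^{-N}(t_0)$. If $t$ is attracted to $o_1(\nu)$, then $\gamma_{2,\nu}^N\circ\gamma_{1,\nu}^{i}(t)\in\inte I$ for large $i$.
\end{proof}

\begin{prop}\label{p.capture}
There are an admissible pair $(\lambda,\mu)$, a number $\sigma$, and $\tau\in\inte I_0$ such that $\{\psi_{ij}\}$ has an expanding covering that captures $\tau$, and $\{\varphi_j\}$ has an expanding covering that captures $0$.
\end{prop}

\begin{proof}
We first choose $\mu$ and $\tau$, according to the two cases in (S4).

\emph{Case} (I). Take $\mu=c_2$ and $\tau=v_0$. As $\theta_2$ is irrational, we can let $i,j\to-\infty$ so that $\psi_{ij}$ converges to $G_p=p\,h_\ta$, for any given $p$ with the sign of $c_2$. The number $p_0=v_0/h_\ta(v_0)$ has this sign, and $G_{p_0}$ fixes $v_0$ with derivative $1/\kappa$. Lemma~\ref{l.family} gives an expanding covering by single letters with $\tau\in I$. In particular it captures $\tau$.

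\emph{Case} (II). For a large $j$ and a small $\nu$, put
\[
\mu=-\frac{(1-\alpha_2^j)\,v_0}{(1-\beta_2^{-j})\,h_\ta(v_0)},\qquad
\tau=v_0-\beta_2^{-j}\mu\,h_\ta(v_0)+\nu .
\]
By (II), the sign of $\mu$ is allowed. Note that $\mu$ is bounded in $j$ and that $\mu h_\ta'(v_0)=\varrho_j$. We have
\[
\psi_{0j}(v_0)=v_0+\nu,\qquad \psi_{j0}(v_0)=v_0+\alpha_2^{-j}\nu .
\]
So these two maps have the form in Lemma~\ref{l.germs}, with
\[
\rho_1=\beta_2^{-j}\varrho_j,\qquad \rho_2=\alpha_2^{-j}\varrho_j,\qquad b_1=1,\qquad b_2=\alpha_2^{-j}.
\]
The equality $b_1/(1-\rho_1)=b_2/(1-\rho_2)$ is equivalent to $\kappa=1$. Hence (S5) gives the hypotheses of the lemma. For large $j$ the map $\psi_{0j}$ contracts $I_0$ into its interior, so $\tau$ is captured.

Now $\tau$, and with it $h_\tb$, is fixed. Choose $|\lambda|$ so that $\rho=\lambda h_\tb'(0)$ satisfies $|\rho|<1<|\beta_1\rho|$ and $\log|\rho|/\log|\beta_1\rho|\notin\mathbb Q$. Put $\sigma=-\lambda h_\tb(0)+\nu'$. Lemma~\ref{l.germs} applies to $\varphi_0$ and $\varphi_1$, with parameter $\nu'$ and
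\[
t_*=0,\qquad(\rho_1,\rho_2)=(\rho,\beta_1\rho),\qquad (b_1,b_2)=(1,\beta_1).
\]
Its last hypothesis holds because $\beta_1\ne1$. For small $\nu'$ the point $0$ is attracted to the fixed point of $\varphi_0$, so it is captured.
\end{proof}

\section{Connecting the blenders}\label{s.connect}

Fix the parameters given by Proposition~\ref{p.capture}. Let $\tA_i$ be the $\ta$-words of the first covering, with limit maps $\psi_i\colon I_i\to I'$ and covered interval $I$. Let $\tB_j$ be the $\tb$-words of the second. From now on $\varphi_j\colon J_j\to J'$ denotes the limit map of $\tB_j$, and $J$ is the covered interval. Let $\tW_0$ be an $\ta$-word with $\psi(\tau)\in\inte I$, followed by a $\tb$-word with $\varphi(0)\in\inte J$.

We apply Lemma~\ref{l.cross} to these words, with a small $\varepsilon$ that depends only on the limit maps. In this section $g$ is any diffeomorphism in the resulting $C^1$ neighbourhood of $g_k$.

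\subsection{The three basic sets}\label{ss.sets}
We recall the usual criterion for hyperbolicity in cross form, see \cite{SSTC}. Let $\Delta'\times\Delta''$ be a product of compact convex bodies. Suppose that finitely many branches of iterates of $g$ have cross maps, relative to this product, that contract it into its interior for the maximum norm. By the contraction principle, each bi-infinite sequence of branches is followed by exactly one orbit. The two standard cone fields are invariant and expanded, so these orbits form a transitive hyperbolic set of u-index $\dim\Delta''$. The points with a given future form a graph over $\Delta'$ in its stable set. Those with a given past form a graph over $\Delta''$ in its unstable set.

We use this criterion three times.
\begin{itemize}[leftmargin=0.6cm]
\item Solve for $v'$ in Lemma~\ref{l.cross}(a). Relative to the product $(s,u,v)\times w$, the word $\tA_i$ has a cross map on $D\cap\{v\in I'\}$ close to $(0,0,\psi_i^{-1}(v),0)$. These words define a set $\Lambda_\ell$ of u-index $\ell$.
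\item In the same way, relative to $s\times(u,v,w)$ on $D\cap\{u\in J'\}$, the words $\tB_j$ define a set $\Lambda_{\ell+2}$ of u-index $\ell+2$.
\item Relative to $(s,u)\times(v,w)$ on $D$, the word $\tW_0$ defines a periodic orbit $\Lambda_{\ell+1}$ of u-index $\ell+1$.
\end{itemize}

An orbit determines its sequence of letters. In each covering, the words are either single letters, or a run of one fixed letter followed by a run of another. So a sequence of letters is cut into words in only one way, and each set is conjugate to a subshift of finite type. It therefore has local product structure and is basic. The sets for $g$ are the continuations of those for $g_k$.

For $i<j$, an unstable graph of $\Lambda_j$ meets a stable graph of $\Lambda_i$. To see this, fix the $j-i$ coordinates that are free in both graphs, taking $u$ in $J'$ and $v$ in $I'$, and apply Brouwer's theorem to the others. It remains to find the connections in the opposite direction.

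\subsection{The non-transverse connections}

\begin{lem}\label{l.connect}
$\Wu(\Lambda_i)\cap\Ws(\Lambda_j)\ne\emptyset$ for all $\ell\le i<j\le\ell+2$.
\end{lem}

\begin{proof}
By Definition~\ref{d.cover}, there are $\rho>0$ and compact intervals $\tilde I_i\subset I_i$ with two properties. Every subset of $I$ of diameter at most $\rho$ lies in some $\tilde I_i$, and the $\rho$-neighbourhood of $\psi_i(\tilde I_i)$ lies in $I$. Choose $\tilde J_j\subset J_j$ in the same way. Let $C\ge1$ bound all $|\psi_i'|$ and $|\varphi_j'|$. We may assume that
\[
\varepsilon<\rho,\qquad 2\varepsilon\diam D\le\rho,\qquad 2C\varepsilon\le1 .
\]
Call a word \emph{good} if it has a $2\varepsilon$-Lipschitz cross map $\Phi\colon D\to D$ whose $u'$ component takes values in $J$ and whose $v$ component takes values in $I$. For small $\varepsilon$, the word $\tW_0$ is good.

\begin{claim}\label{c.good}
If $\tW$ is good, there are $i$ and $j$ such that $\tA_i\tW\tB_j$, $\tA_i\tW\tW_0$, and $\tW_0\tW\tB_j$ are good.
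\end{claim}

\begin{proof}
The image of $\Phi$ has diameter at most $\rho$. So its $v$ component lies in some $\tilde I_i$, and its $u'$ component lies in some $\tilde J_j$. Let $F=(F^-,F^+)$ and $G=(G^-,G^+)$ be the cross maps of $\tA_i$ and $\tB_j$. An orbit segment $z_0,z_1,z_2,z_3$ following $\tA_i$, $\tW$, $\tB_j$ is given by
\[
(z_1^-,z_0^+)=F(z_0^-,z_1^+),\quad (z_2^-,z_1^+)=\Phi(z_1^-,z_2^+),\quad (z_3^-,z_2^+)=G(z_2^-,z_3^+).
\]
The components $F^-$ and $G^+$ are $\varepsilon$-close in $C^1$ to the constants $(0,0)$ and $(\tau,0)$. Hence, for given data $(z_0^-,z_3^+)\in D$, the pair $(z_1^-,z_2^+)$ is the fixed point of a $2\varepsilon^2$-contraction of $D$. This fixed point is an $\varepsilon$-Lipschitz function of the data, so $(z_2^-,z_1^+)$ is $2\varepsilon^2$-Lipschitz. Therefore $(z_3^-,z_0^+)$ has Lipschitz constant at most $2C\varepsilon^2+\varepsilon\le2\varepsilon$.

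The $v$ coordinate of $z_0$ is $\varepsilon$-close to $\psi_i(\tilde I_i)$, so it lies in $I$. Likewise the $u$ coordinate of $z_3$ lies in $J$. Thus $\tA_i\tW\tB_j$ is good.

The cross map of $\tW_0$ is $\varepsilon$-Lipschitz and has the required values on all of $D$. So it can replace $F$ or $G$ in this argument.
\end{proof}

Start with $\tW_0$ and apply the first extension in the claim repeatedly. We obtain longer and longer orbit segments whose central parts stay in a compact set. A limit orbit follows $\tW_0$, preceded by infinitely many words $\tA_i$ with $v\in I$, and followed by infinitely many words $\tB_j$ with $u\in J$. It lies in $\Wu(\Lambda_\ell)\cap\Ws(\Lambda_{\ell+2})$. The other two extensions give the other two intersections.
\end{proof}

\subsection{Proof of (1)$\Rightarrow$(3) and of Theorem~\ref{t.B}}
By Lemma~\ref{l.simple} we may assume that the contour is simple. The diffeomorphisms $g_k$ tend to $f$ in $C^\infty$. If $V$ is small and $k$ is large, all the passages used above lie in $U$. Section~\ref{ss.sets} and Lemma~\ref{l.connect} apply to a $C^1$ neighbourhood of $g_k$, and this proves (3).

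In that neighbourhood the three sets belong to one chain recurrence class. For a $C^1$ generic diffeomorphism, the chain recurrence class of a periodic orbit is its homoclinic class \cite{BC}. This gives the last assertion of Theorem~\ref{t.B}. \qed

\section{Obstructions to robust cycles}\label{s.obstruction}

In Sections~\ref{ss.two} and~\ref{ss.passages} we only assume that \eqref{e.split} extends to a dominated splitting over $\{P,Q\}\cup\cO(Y)$. We also allow $K$ to be any compact set with pairwise disjoint iterates that converge uniformly to $P$ and $Q$. This generality is needed in Section~\ref{s.example}.

\subsection{Two orbits following $Y$}\label{ss.two}
Two points $H,\tilde H\in\Ws(P)$ are \emph{separated} if, in a chart at $P$, the direction of $f^j(H)-f^j(\tilde H)$ tends to $E_2$. In particular, $H$ is separated from $P$ exactly when $H\notin\Wss(P)$. Two points of $\Wu(Q)$ are \emph{separated} if the direction of the difference of their backward iterates tends to $E_1$.

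Let $g_k\to f$ in $C^1$, and let $P_k$ and $Q_k$ be the continuations of the saddles. We usually omit the index $k$ from other quantities. Consider $g_k$-orbit segments $(z_i)_{-m\le i\le n}$ with $m,n\to\infty$. They \emph{follow $Y$ from $H\in\Ws(P)$ to $H'\in\Wu(Q)$} if:
\begin{itemize}[leftmargin=0.6cm]
\item $z_{-m}\to H$, $z_0\to Y$, and $z_n\to H'$;
\item for each $\rho>0$ there is $j$ such that, for large $k$, the point $z_i$ is $\rho$-close to $f^i(Y)$ whenever $-m+j\le i\le n-j$.
\end{itemize}

\begin{lem}\label{l.two}
Let $(z_i)$ and $(\tilde z_i)$ follow $Y$, from $H$ to $H'$ and from $\tilde H$ to $\tilde H'$, with the same $m$ and $n$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=0.9cm]
\item If $H$ and $\tilde H$ are separated, then $\liminf m/n\ge\theta_2$. If $H'$ and $\tilde H'$ are separated, then $\limsup m/n\le\theta_1$.
\end{enumerate}
Suppose now that $g_k\to f$ in $C^2$ and that $\alpha_2,\beta_2>0$. Let $\alpha$ and $\beta$ be the continuations of these two multipliers for $g_k$. After multiplying $\eta$ by a positive constant that depends only on $f$, we have:
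\begin{enumerate}[resume,label=\textup{(\alph*)},leftmargin=0.9cm]
\item There is $\Delta\in\mathbb R$, equal to $\xi(H')-\xi(\tilde H')$ if $H',\tilde H'\in\Wuu(Q)$, such that
\[
\alpha^m\big(\eta(H)-\eta(\tilde H)+o(1)\big)=\beta^{-n}\big(\Delta+o(1)\big).
\]
\item Let $H'\in\Wuu(Q)$ and $Dg_k^{m+n}(z_{-m})\,e_k=R_k\,e_k'$, where $R_k\in\mathbb R$, $e_k\to e\in T_H\Ws(P)$, and $e_k'\to e'\in T_{H'}\Wuu(Q)$. Then
\[
\alpha^m\big(d\eta(e)+o(1)\big)=R_k\,\beta^{-n}\big(d\xi(e')+o(1)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose charts around the points $f^i(Y)$, using the chart at $P$ for $i\ll0$ and the chart at $Q$ for $i\gg0$. The sequence of matrices $Df(f^i(Y))$ has a dominated splitting. We use two standard consequences of the contraction of cones. First, every uniformly close sequence $(L_i)$ has a nearby dominated splitting. Second, knowing $L_{i-j},\dots,L_{i+j}$ up to an error $\varepsilon$ determines the splitting at time $i$ up to $O(\varepsilon+\vartheta^j)$. Here and below $\vartheta$ denotes some constant in $(0,1)$.

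The assertions do not change if we subtract a constant from $m$ and $n$. So we may assume that both segments stay in a small neighbourhood of the orbit of $Y$. For $-m\le i<n$, let $L_i$ be the mean of $Dg_k$ over the segment $[z_i,\tilde z_i]$. For the other $i$, let $L_i=Df(f^i(Y))$. The differences $\delta_i=z_i-\tilde z_i$ satisfy $\delta_{i+1}=L_i\delta_i$.

Let $\omega_i$ be the linear form whose kernel is the space $E_0\oplus E_1\oplus E_3$ of this sequence at time $i$. We normalize it to agree with $\omega_P$ on $E_2(P)$ for $i\ll0$, with $\omega_Q$ on $E_2(Q)$ for $i\gg0$, and with a fixed form on $E_2(f^i(Y))$ otherwise. Then $\omega_{i+1}\circ L_i=a_i\,\omega_i$, with $a_i$ bounded away from zero and infinity, and
\begin{equation}\label{e.product}
\omega_n(\delta_n)=\Big(\prod_{i=-m}^{n-1}a_i\Big)\,\omega_{-m}(\delta_{-m}).
\end{equation}
At a time in $[-m,0]$ at distance $j$ from both ends, the two orbits are $O(\vartheta^j)$-close to $P_k$. At such a time $a_i-\alpha_2\to0$ as $j,k\to\infty$. In the $C^2$ case, $a_i=\alpha+O(\vartheta^j)$. The same holds on $[0,n]$, with $\beta_2$ and $\beta$.

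As $k\to\infty$, the forms $\omega_{-m+j}$ and the numbers $a_{-m+j}$ converge for each $j\ge0$. Call the limits $\bar\omega_j$ and $\bar a_j$. Then $\bar\omega_j\to\omega_P$ as $j\to\infty$, and
\begin{equation}\label{e.entry}
\bar\omega_j\big(f^j(H)-f^j(\tilde H)\big)=\bar a_0\cdots\bar a_{j-1}\,\bar\omega_0(H-\tilde H).
\end{equation}

(a) If $H$ and $\tilde H$ are separated, the left side of \eqref{e.entry} is nonzero for large $j$. So $\bar\omega_0(H-\tilde H)\ne0$. As $\omega_n(\delta_n)$ is bounded, the product in \eqref{e.product} is bounded. Its modulus is $|\alpha_2|^m|\beta_2|^n\exp(o(m+n))$, which gives the first assertion. The second follows by reversing time.

(b) Divide the product in \eqref{e.product} by $\alpha^m\beta^n$, and split it at the times $-m/2$ and $n/2$. By the exponential estimates and dominated convergence, the three factors converge to nonzero numbers $\Pi_P$, $\Pi_Y$, and $\Pi_Q$. The number $\Pi_Y$ is computed from $Df$ along the orbit of $Y$ alone. It is positive because $\omega_P$ and $\omega_Q$ are compatible.

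Here $\Pi_P=\prod_{j\ge0}(\bar a_j/\alpha_2)$, and $\bar\omega_j-\omega_P=O(\vartheta^j)$. Also, the points $f^j(H)$ and $f^j(\tilde H)$ are $O(c^j)$ for every $c>\alpha_2$. Dividing \eqref{e.entry} by $\alpha_2^j$ and using \eqref{e.xieta}, we get
\[
\Pi_P\,\bar\omega_0(H-\tilde H)=\eta(H)-\eta(\tilde H).
\]
Put $\Delta=\Pi_Q^{-1}\lim_k\omega_n(\delta_n)$. If $H',\tilde H'\in\Wuu(Q)$, the same computation at $Q$ gives $\Delta=\xi(H')-\xi(\tilde H')$. Now \eqref{e.product} is (b), once $\eta$ is replaced by $\Pi_Y\eta$.

(c) Take $\tilde z_i=z_i$, and repeat the proof of (b) with the iterates of $e_k$ in place of the $\delta_i$.
\end{proof}

\subsection{Passages of a cycle}\label{ss.passages}
Suppose that diffeomorphisms arbitrarily $C^r$ close to $f$ have robust cycles of type $(\ell,\ell+2)$ in arbitrarily small neighbourhoods of $\Upsilon$. By the Kupka--Smale theorem, there are $g_k\to f$ in $C^r$ such that:
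\begin{enumerate}[leftmargin=1.1cm]
\item[(C1)] $\Wu(P_k)\cap\Ws(Q_k)=\emptyset$;
\item[(C2)] $g_k$ has a cycle between transitive hyperbolic sets $\Lambda_k^-$ and $\Lambda_k^+$ of u-indices $\ell$ and $\ell+2$. The unions $C_k$ of these sets with one connecting orbit in each direction accumulate only on $\Upsilon$.
\end{enumerate}
Each $C_k$ is compact, invariant, and chain transitive.

Fix small neighbourhoods of $K$ and of $Y$ that isolate them in $\Upsilon$. For large $k$, an orbit in $C_k$ visits them alternately. In this section and the next, a \emph{passage} is a visit to the neighbourhood of $Y$. We denote by $m$ the time since the previous visit near $K$, and by $n$ the time until the next one. These two visits are the \emph{start} and the \emph{end} of the passage. If there is no previous visit, the orbit lies in $\Wu(P_k)$; we then put $m=\infty$ and say that the passage starts at $P$. Similarly, $n=\infty$ for a passage that ends at $Q$.

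By (C1), $m$ and $n$ are never both infinite. By chain transitivity, if $P_k\in C_k$ then some passage starts at $P$, and if $Q_k\in C_k$ then some passage ends at $Q$.

A \emph{sequence of passages} $\pi$ consists of one passage of $C_k$ for each $k$ in a subsequence. We pass freely to further subsequences. Thus the starts converge to some $H\in K\cup\{P\}$, the ends converge to some $H'\in K\cup\{Q\}$, and $m/n$ converges in $[0,\infty]$. We say that $\pi$ \emph{starts} at $H$ and \emph{ends} at $H'$, and we call the limit of $m/n$ its \emph{slope}.

To \emph{compare} two sequences $\pi$ and $\tilde\pi$, we apply Lemma~\ref{l.two} on the time interval $[-\bar m,\bar n]$, where
\[
\bar m=\min\{m,\tilde m\},\qquad \bar n=\min\{n,\tilde n\}.
\]
If, say, $m\le\tilde m$, the limits at time $-\bar m$ are $H$ and $f^j(\tilde H)$. Here $j=\lim(\tilde m-m)$ and $f^\infty(\tilde H)=P$. If $\bar m=\infty$, we replace it by $\bar n^2$, and both limits are $P$. We use the symmetric conventions at time $\bar n$.

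\subsection{Proof of (2)$\Rightarrow$(1) for $r=1$}
Now let $\Upsilon$ be a dominated contour. For large $k$ the splitting extends to $C_k$.

\begin{claim}\label{c.exist}
There are sequences $\pi^-$ of slope at least $\theta_2$ and $\pi^+$ of slope at most $\theta_1$. Moreover, given any continuous norm near $K$, we can choose $\pi^-$ so that either it starts at $P$, or its passages do not expand $E_2$ from start to end.
\end{claim}

\begin{proof}
If $P_k\in C_k$, take a passage that starts at $P$. Otherwise $\Lambda_k^-$ contains neither saddle, so all its passages are finite. The bundle $E_2$ is contracted on $\Lambda_k^-$, so one of these passages does not expand it. The growth of $E_2$ along a passage is $|\alpha_2|^m|\beta_2|^n\exp(o(m+n))$, and hence the slope is at least $\theta_2$. The case of $\pi^+$ is symmetric.
\end{proof}

\begin{claim}\label{c.coexist}
Let $\pi$ have slope at least $\theta_2$ and let $\tilde\pi$ have slope at most $\theta_1$, along the same subsequence. Then $\pi$ ends in $K\cap\Wuu(Q)$ or $\tilde\pi$ starts in $K\cap\Wss(P)$.
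\end{claim}

\begin{proof}
The numbers $n$ and $\tilde m$ are finite, so $\pi$ ends in $K$ and $\tilde\pi$ starts in $K$. Suppose that the claim fails, and compare the two sequences.

If $m-\tilde m\to+\infty$, the limits at time $-\bar m$ are $P$ and a point outside $\Wss(P)$. Then $\liminf\bar m/\bar n\ge\theta_2$ by Lemma~\ref{l.two}(a). If $m-\tilde m$ is bounded above, the same inequality follows from $\bar m\ge m-O(1)$ and $\bar n\le n$. Symmetrically, $\limsup\bar m/\bar n\le\theta_1$. This contradicts $\theta_1<\theta_2$.
\end{proof}

The two claims show that $\Upsilon$ contains a strong connection. \qed

\subsection{End of the proof of Theorem~\ref{t.A}}
Let $r\ge2$. Suppose that (2) holds and that every strong connection is blocked. We derive a contradiction. We may assume that
\begin{equation}\label{e.regime}
\text{every sequence of slope at least $\theta_2$ ends in $K\cap\Wuu(Q)$.}
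\end{equation}
Indeed, if one does not, restrict to its subsequence. By Claim~\ref{c.coexist}, property \eqref{e.regime} then holds for $f^{-1}$.

By Claim~\ref{c.exist}, the set $K\cap\Wuu(Q)$ is nonempty. Its points are blocked, so $\alpha_2,\beta_2>0$ and parts (b) and (c) of Lemma~\ref{l.two} apply. Extend $\xi$ by zero outside $\Wuu(Q)$. For a sequence $\pi$ from $H$ to $H'$, put
\[
\Theta(\pi)=\alpha^m\eta(H)-\beta^{-n}\xi(H'),\qquad |\pi|=\alpha^m+\beta^{-n},
\]
where $\alpha^\infty=\beta^{-\infty}=0$. Any two sequences satisfy
\begin{equation}\label{e.theta}
\Theta(\pi)-\Theta(\tilde\pi)=o\big(|\pi|+|\tilde\pi|\big).
\end{equation}
If both limits at time $\bar n$ lie in $\Wuu(Q)$, this is Lemma~\ref{l.two}(b). Otherwise one of the sequences, say $\pi$, ends outside $\Wuu(Q)$ and has $n-\bar n$ bounded. By \eqref{e.regime} its slope is less than $\theta_2$, so $\beta^{-\bar n}=o(\alpha^m)$. All the terms containing $\beta$ are then negligible, and \eqref{e.theta} again follows from Lemma~\ref{l.two}(b).

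Next we choose a norm near $K$. At $H\in K\cap\Wuu(Q)$, let the unit vector $e\in E_2(H)$ satisfy $|d\xi(e)|=|\xi(H)|$. As $|\kappa(H)|>1$, we get
\begin{equation}\label{e.norm}
|d\eta(e)|>|\eta(H)|.
\end{equation}
At the other points of $K$, choose the unit vector of $E_2$ so long that \eqref{e.norm} also holds.

Let $\pi^-$ be given by Claim~\ref{c.exist} for this norm, and let it go from $H$ to $H'$. The point $H'$ is blocked. Changing the signs of both $\xi$ and $\eta$ if necessary, we have $\xi(H')<0$ and
\[
H'\in K^-=\{Z\in K\colon \eta(Z)<0\}.
\]
We claim that, for some $c>0$ and all large $k$,
\begin{equation}\label{e.positive}
\Theta(\pi^-)\ge c\,|\pi^-| .
\end{equation}
This is clear if $m=\infty$. Otherwise, Lemma~\ref{l.two}(c) with $|R_k|\le1$ gives
\[
\alpha^m\big(|d\eta(e)|+o(1)\big)\le\beta^{-n}\big(|\xi(H')|+o(1)\big),
\]
and \eqref{e.positive} follows from \eqref{e.norm}.

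By \eqref{e.theta} and \eqref{e.positive}, no sequence $\pi$ satisfies $\Theta(\pi)\le-c'|\pi|$ with $c'>0$. Let $\pi$ start in $K^-\cup\{P\}$. If $\alpha^m\beta^n\to\infty$, that inequality would hold. So $\alpha^m\beta^n$ is bounded. Hence $\pi$ has slope at least $\theta_2$ and ends at a blocked point of $\Wuu(Q)$. If $\xi$ were positive there, the same inequality would hold. Thus $\xi$ is negative there, and so is $\eta$.

We have shown that, for large $k$, every passage that starts at $P$ or near $K^-$ ends near $K^-$. Consider a fine pseudo-orbit in $C_k$ issued from a visit near $K^-$. Either it follows a passage that starts near $K^-$, or it comes close to $P_k$ and then follows a passage that starts at $P$. In both cases its next visit near $K$ is near $K^-$.

The set $C_k$ is chain transitive and contains the ends of the passages of $\pi^-$. So all its visits near $K$ are near $K^-$. Then $\pi^+$ starts in $K^-$, and its slope is at least $\theta_2$. This contradicts Claim~\ref{c.exist}. \qed

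\section{A cycle that generates no robust cycle of co-index two}\label{s.example}

We now prove Theorem~\ref{t.C}. In the example, the whole intersection $\Wu(Q)\cap\Ws(P)$ is the orbit of a small two-sphere. There is no dominated splitting along this sphere, so Theorem~\ref{t.A} does not apply.

\subsection{Construction}
Decompose $\mathbb S^4$ into handles as follows. Start with two $0$-handles. Attach a $3$-handle to one of them, obtaining $\mathbb S^3\times[0,1]$. Join one boundary component $N$ of this set to the other $0$-handle by a $1$-handle. Close with two $4$-handles.

The time-one map $f_0$ of a corresponding descending gradient flow has two sinks, two sources, a saddle $Q$ of u-index $3$, and a higher saddle $P$ of u-index $1$. Choose the metric so that $f_0$ is linear near the saddles, with positive eigenvalues whose logarithms are
\begin{equation}\label{e.exponents}
(-5,-4,-1,1)\ \text{ at }P,\qquad (-1,1,4,5)\ \text{ at }Q .
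\end{equation}
Then $\theta_1=1/4$ and $\theta_2=4$.

Each of the curves $\Wu(P)$ and $\Ws(Q)$ crosses the region between $N$ and $f_0(N)$ along one arc. Compose $f_0$ with a diffeomorphism supported in this region, so that the two arcs meet at exactly one point $Y$, with a generic derivative there. Call the result $f_1$. Every orbit of $f_1$ goes from a fixed point to a fixed point, and the only orbit between saddles is $\cO(Y)$. The invariant flags of the two saddles are transverse at $Y$, so \eqref{e.split} extends to a dominated splitting over $\{P,Q\}\cup\cO(Y)$.

Away from the fixed points, $\Wu(Q)$ and $\Ws(P)$ are disjoint closed hypersurfaces. A generic arc joining them is transverse to both. By dimension, it also avoids the fixed points, the manifolds $\Wu(P)$, $\Ws(Q)$, $\Wuu(Q)$, $\Wss(P)$, and its own iterates. Take a subarc $\Gamma$ from $X^-\in\Wu(Q)$ to $X^+\in\Ws(P)$ that meets the hypersurfaces only at its endpoints.

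\begin{claim}\label{c.wander}
The arc $\Gamma$ has a neighbourhood $\Omega$ that is disjoint from $\Wu(P)\cup\Ws(Q)$ and from $f_1^j(\Omega)$ for all $j\ne0$.
\end{claim}

\begin{proof}
Otherwise there are longer and longer orbit segments of one of three kinds: from ever closer to $\Gamma$ to ever closer to $\Gamma$, from $\Wu_\loc(P)$ to ever closer to $\Gamma$, or from ever closer to $\Gamma$ to $\Ws_\loc(Q)$. A limit in $\Gamma$ of initial points is not in the basin of a sink, so it is $X^+$. Likewise a limit in $\Gamma$ of final points is $X^-$. Hence the segments follow $Y$, from $X^+$ or $P$, to $X^-$ or $Q$.

Compare them with the orbit of $Y$ itself. If they start at $X^+$, Lemma~\ref{l.two}(a) gives $\liminf m/n\ge4$. If they lie in $\Wu(P)$, we get this inequality by extending them backward. Symmetrically, $\limsup m/n\le1/4$. At most one of the two ends is extended, so we have a contradiction.
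\end{proof}

Transport the linear coordinates $x$ and $y$ by $f_1$ to neighbourhoods of $X^-$ and $X^+$. Inside $\Omega$, take a thin tube with coordinates $(p,q)$, where $p\in\mathbb R^3$ is small and $q$ lies in a neighbourhood of $[0,1]$. We require that it meet $\Wu(Q)$ in $\{q=0\}$ and $\Ws(P)$ in $\{q=1\}$, and that
\[
x=x(X^-)+(q,p_1,p_2,p_3)\ \text{ near }X^-,\qquad y=y(X^+)+(p_1,p_2,p_3,q-1)\ \text{ near }X^+ .
\]
This is possible after changing the signs of $x_0$, $y_0$, $y_3$ to match directions and orientations.

For small $\varepsilon>0$, let $h(p,q)=(p,h_p(q))$ be a diffeomorphism compactly supported in the tube, with
\[
h_p(q)=q+1+\varepsilon^2-|p|^2\ \text{ near }\{q=0,\ |p|\le\varepsilon\},\qquad h_p(0)<1\ \text{ for }|p|>\varepsilon .
\]
Define $f=f_1\circ h$.

By Claim~\ref{c.wander}, an orbit of $f$ meets the tube at most once. So it still goes from a fixed point to a fixed point. The only orbits between saddles are those of $Y$ and of the sphere
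\[
K=\{q=0,\ |p|=\varepsilon\}\subset\Wu(Q)\cap\Ws(P).
\]
Hence $f$ has a cycle of type $(1,3)$. Its chain recurrent set consists of the sinks, the sources, and the set $\Upsilon$ in \eqref{e.contour}.

Near $K$, transport both systems of coordinates by $f$. Up to additive constants,
\begin{equation}\label{e.model}
x=(q,p_1,p_2,p_3),\qquad y=(p_1,p_2,p_3,q-|p|^2).
\end{equation}
We record two properties.

\smallskip
\noindent(K1) Two points of $\Ws(P)$ are separated exactly when their values of $y_2$ differ. Two points of $\Wu(Q)$ are separated exactly when their values of $x_1$ differ. For small $\varepsilon$, these two functions are nonzero and almost constant on $K$. So a point of $K$ is separated from $P$ and from all points of $f^j(K)$, $j\ge1$, in $\Ws(P)$. It is also separated from $Q$ and from all points of $f^{-j}(K)$, $j\ge1$, in $\Wu(Q)$.

\smallskip
\noindent(K2) Let $F\subset K$ be finite and suppose that $p_j\ne0$ on $F$. By \eqref{e.model}, the forms $dx_0,\dots,dx_{j-1},dy_j,\dots,dy_3$ are independent on $F$. This means that the space $E_j\oplus\dots\oplus E_3$ coming from $Q$ is transverse to the space $E_0\oplus\dots\oplus E_{j-1}$ coming from $P$. So these two spaces form a dominated splitting over $\{P,Q\}\cup\cO(Y)\cup\cO(F)$.

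\subsection{Proof of Theorem~\ref{t.C}}
Suppose that $f$ is a $C^1$ limit of diffeomorphisms with robust cycles of co-index two. Sinks and sources belong to no cycle, so these cycles have type $(1,3)$. The chain recurrent set varies upper semicontinuously, so the cycles accumulate only on $\Upsilon$. We thus have $g_k\to f$ satisfying (C1) and (C2).

\begin{claim}\label{c.volume}
There are sequences $\pi^+$ of slope at most $5/2$ and $\pi^-$ of slope at least $2/5$.
\end{claim}

\begin{proof}
If $Q_k\in C_k$, take a passage that ends at $Q$. Otherwise all passages of $\Lambda_k^+$ are finite, and one of them expands the three-dimensional unstable volume. By \eqref{e.exponents}, a passage multiplies any three-dimensional volume by at most $\exp(-4m+10n+o(m+n))$. This gives $\pi^+$. Reversing time gives $\pi^-$.
\end{proof}

Let $H^+\in K$ be the start of $\pi^+$ and let $H^-\in K$ be the end of $\pi^-$. Put
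\[
F=\{Z\in K\colon y_2(Z)=y_2(H^+),\ x_1(Z)=x_1(H^-)\}.
\]

\begin{claim}\label{c.rigid}
For large $k$, all passages of $C_k$ have the same finite $m$ and $n$, and $\lim m/n\in[2/5,5/2]$. The visits of $C_k$ near $K$ accumulate only on $F$.
\end{claim}

\begin{proof}
Compare an arbitrary sequence $\pi$, starting at $H$, with $\pi^+$. Write $(m^+,n^+)$ for the times of $\pi^+$. Suppose that $m\ne m^+$ along a subsequence, or that $y_2(H)\ne y_2(H^+)$. By (K1) the limits at time $-\bar m$ are separated, so $\liminf\bar m/\bar n\ge4$.

If $n\ne n^+$, the limits at time $\bar n$ are separated too, and $\limsup\bar m/\bar n\le1/4$. If $n=n^+$, then $\limsup\bar m/\bar n$ is at most the slope of $\pi^+$, hence at most $5/2$. Both cases are impossible.

So for large $k$ all passages have the same finite $m$, and their starts accumulate only on $\{y_2=y_2(H^+)\}$. Comparison with $\pi^-$ gives the corresponding statement for $n$ and the ends. It follows that $C_k$ contains neither $P_k$ nor $Q_k$. Hence each visit near $K$ is both a start and an end.
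\end{proof}

By \eqref{e.model}, the coordinates $p_1$ and $p_3$ are constant on $F$. So there are two cases.

\smallskip
\emph{Case 1: $p_2\ne0$ on $F$.} By (K2), the set $C_k$ has a dominated splitting into two planes. Along a passage, the first plane grows by at most $\exp(-4m+n+o(m+n))$. The second grows by at least $\exp(-m+4n+o(m+n))$. By Claim~\ref{c.rigid}, $C_k$ is hyperbolic of u-index $2$. This contradicts (C2).

\smallskip
\emph{Case 2: $F$ is a single point, with $p_2=0$.} Then $p_1\ne0$ or $p_3\ne0$. Suppose that $p_1\ne0$. By (K2), $C_k$ has a dominated splitting whose first bundle $E_0$ is a line. This line is uniformly contracted, with constants independent of $k$, because it is contracted at both saddles. On $\Lambda_k^+$ it is the stable bundle.

The connecting orbit from $\Lambda_k^-$ to $\Lambda_k^+$ lies in the stable manifold of an orbit of $\Lambda_k^+$. These two distinct orbits eventually visit the neighbourhood of $K$ at the same times. All passages have the same $m$ and $n$, so they do so at all times. All these visits are close to the single point of $F$. Hence the supremum over all times of the distance between the two orbits tends to zero as $k\to\infty$.

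As in Lemma~\ref{l.two}, the difference of the two orbits evolves by matrices uniformly close to $Dg_k$. At large positive times it lies in a narrow cone around $E_0$. Under backward iteration this cone field is invariant and its vectors grow exponentially. So the difference cannot stay small in the past, and we have a contradiction.

If $p_3\ne0$, the same argument applies with time reversed, using $E_3$ and $\Lambda_k^-$. This completes the proof of Theorem~\ref{t.C}. \qed

\end{document}
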